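\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\W}{{\rm W}}
\newcommand{\M}{{\rm M}}
\newcommand{\B}{{\rm B}}
\newcommand{\RR}{{\rm R}}
\newcommand{\MSL}{{\rm MSL}}
\newcommand{\MSO}{{\rm MSO}}
\newcommand{\LTens}{\otimes^{\rm L}}
\newcommand{\Ahat}{\hat A}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{nota}[defi]{Notation}
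\theoremstyle{remark}
\newtheorem{rema}[defi]{Remark}
\newtheorem{exam}[defi]{Example}

\title{Birational invariance of push-forwards for Witt groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in characteristic zero, the push-forward of the unit form of a smooth oriented variety depends only on its function field and on its orientation at the generic point. In particular, the cohomology of a square root of the canonical bundle and the $\Ahat$-genus are invariant under birational maps respecting the orientation. We then show that birational equivalence generates the whole kernel of the map from the $\eta$-periodic special linear cobordism ring to Witt groups, with no prime inverted. This characterizes Witt groups by a universal property.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Push-forwards tie a cohomology theory to birational geometry. For $K$-theory in characteristic zero, the link is well understood. If $f$ is a proper morphism with smooth source $X$, the complex $\RR f_*\cO_X$ is a birational invariant of $X$, and Levine and Morel \cite[\S 4.3]{LM} proved that $K$-theory is universal among oriented theories for this property. This article establishes both statements for Witt groups.

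Witt groups are not an oriented theory, and the push-forward constructed by Calm\`es and Hornbostel \cite{CH} can be applied to the unit form only once an \emph{orientation} is given, that is, a line bundle $L$ and an isomorphism $L^{\otimes 2}\simeq\omega_X$. When $X$ is smooth and proper of dimension $n$ over a field $k$, the result is a class
$$\chi(X)\in\W^{-n}(k).$$
This group is zero unless $4$ divides $n$, in which case it is $\W(k)$ and $\chi(X)$ is given by Serre duality on $H^{n/2}(X,L)$. There are two reasons to doubt that such a class has a birational meaning. Blowing up a smooth centre of even codimension destroys every orientation, so the usual factorization of a birational map leaves the class of oriented varieties. Moreover, over $\bbC$ the Euler characteristic of $L$ is the $\Ahat$-genus, whereas the only Chern numbers invariant under all birational maps are the multiples of the Todd genus \cite{Rosenberg}.

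\medskip
At the generic point, an orientation is a rational $n$-form up to squares. We call two oriented varieties \emph{birationally equivalent} if some birational map matches these square classes. Our first main result (Theorem \ref{Inv_theo}) says that in this case there is an isometry
$$\RR f_*L\simeq \RR f'_*L'$$
of symmetric complexes. It holds over any base $S$ of finite type over $k$, singular or not, and with a twist by any line bundle on $S$. Thus the push-forward of the unit form to the coherent Witt group of $S$ is a birational invariant. So are all the groups $H^i(X,L)$ and, over $\bbC$, the $\Ahat$-genus, the higher $\Ahat$-genera and Hitchin's $\alpha$-invariant.

The second main result (Theorem \ref{Univ_theo}) is a converse. The universal home for push-forwards of this kind is special linear cobordism with the Hopf map inverted. Let $\M_*(k)$ be its coefficient ring, and let $\B_*(k)$ be the $\W(k)$-span of the differences of birationally equivalent oriented varieties. We prove that $\chi$ induces an isomorphism
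$$\M_*(k)/\B_*(k)\ \simeq\ \bigoplus_{n\geq0}\W^{-n}(k).$$
In other words, every $\W(k)$-linear cobordism invariant that is also a birational invariant is a multiple of $\chi$. It follows that the Witt groups of any smooth variety are obtained from its cobordism groups by imposing birational equivalence on the coefficients and inverting the class of one hyperk\"ahler fourfold (Corollary \ref{Univ_coro}). It is essential that $2$ is not inverted here, since $\W(k)[1/2]=0$ for every field that is not formally real.

\medskip
Some special cases and relatives of these results were known. Balmer and Calm\`es \cite{BC} study the push-forward along a single blow-up, which is split surjective when the codimension is odd. The invariance of the $\Ahat$-genus under such a blow-up is contained in H\"ohn's work on elliptic genera \cite{Hoehn}. Elliptic genera and their higher versions are also invariant under flops and $K$-equivalence, by work of Totaro \cite{Totaro}, Wang \cite{Wang}, and Borisov and Libgober \cite{BL}. Our equivalence relation is much coarser than these; for instance, it does not preserve the signature (Example \ref{quadric_exam}). On the cobordism side, Ananyevskiy \cite{Ananyevskiy} recovered Witt groups from cobordism by a change of coefficients. Bachmann and Hopkins \cite{BH} showed by homotopical methods that $\M_*(k)$ is a polynomial ring over $\W(k)$, and Zolotarev \cite{Zolotarev} refined their computation. We use these three works. What we add is the birational description of the kernel of $\chi$.

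\medskip
Here is an outline of the proofs. To cross the non-orientable models, we attach to a rational $n$-form $\varphi$ the line bundle $\cO(\lfloor\divi(\varphi)/2\rfloor)$ on every smooth model. It carries a symmetric pairing, which is degenerate in general. As long as the divisors where $\varphi$ has odd order cross normally, its derived direct image is unchanged by a blow-up. Weak factorization \cite{AKMW} then gives the first theorem. The computation with integral parts is of the kind familiar from vanishing theorems \cite{EV}, and weak factorization was used in a similar way for higher Todd genera by Block and Weinberger \cite{BW}.

For the converse, we construct polynomial generators of $\M_*(k)$ out of Hilbert schemes of two points. The first generator is the Hilbert square of a quartic surface. The others are combinations of Hilbert squares of variants of Milnor's hypersurfaces, and each of these Hilbert squares is birationally equivalent to a product of projective lines. The varieties $Z$ whose Hilbert squares we take have no real points. The real locus of the Hilbert square is therefore the quotient of $Z(\bbC)$ by conjugation, and its Pontryagin numbers are half those of $Z(\bbC)$. This factor is exactly what is needed at the prime $2$.

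\medskip
The base field has characteristic zero throughout, because we use resolution of singularities and weak factorization. We do not know whether the first theorem holds in positive characteristic, as its analogue for the structure sheaf does \cite{CR}.

\medskip
Section \ref{Or_sec} introduces orientations and their generic versions. Section \ref{Inv_sec} proves birational invariance, and Section \ref{Cons_sec} draws consequences in special cases. Section \ref{Cob_sec} states what we need about cobordism. The Hilbert squares are studied in Section \ref{Hilb_sec}, and Section \ref{Univ_sec} proves the universal property. The appendix contains a lemma on binomial coefficients.

\section{Orientations and half-forms}\label{Or_sec}

Let $k$ be a field of characteristic zero. A variety is an integral separated $k$-scheme of finite type. We fix a separated $k$-scheme $S$ of finite type, a line bundle $N$ on $S$ and an integer $n\geq0$. The pull-backs of $N$ are still written $N$. Let $\omega_S^\bullet$ be the normalized dualizing complex of $S$ over $k$, and put
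$$K=\omega_S^\bullet\otimes N[-n].$$
If $V$ is a smooth variety of dimension $n$ and $f:V\to S$ is proper, Grothendieck duality identifies $f^!K$ with the line bundle $\omega_V\otimes N$ and provides a trace
$${\rm tr}_f:\RR f_*(\omega_V\otimes N)\to K.$$
Traces are compatible with composition and with restriction to open subsets of the target.

\begin{defi}
An \emph{oriented variety over $(S,N)$} is a smooth variety $X$ of dimension $n$ with a proper morphism $f:X\to S$, a line bundle $L$ and an isomorphism $\rho:L^{\otimes2}\to\omega_X\otimes N$. If no base is mentioned, $S$ is $\Spec k$ and $N$ is trivial.
\end{defi}

The pair $(L,\rho)$ is a symmetric form for the duality given by $f^!K$. It is the unit form of $X$, transported by the orientation. Its push-forward in the sense of \cite[Theorem 4.4]{CH} is the complex $\RR f_*L$ with the form adjoint to
\begin{equation}\label{push_eq}
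\RR f_*L\LTens\RR f_*L\longrightarrow\RR f_*(L\otimes L)\xrightarrow{\ \rho\ }\RR f_*(\omega_X\otimes N)\xrightarrow{\ {\rm tr}_f\ }K.
\end{equation}

\begin{nota}
We write $\chi(X/S)\in\W^0(S,K)$ for the Witt class of this form. When $S=\Spec k$, we write $\chi(X)\in\W^{-n}(k)$.
\end{nota}

If $s$ is a nonzero rational section of $L$, then $\varphi=\rho(s\otimes s)$ is a rational section of $\omega_X\otimes N$ with divisor $2\divi(s)$. Another choice of $s$ multiplies $\varphi$ by a square. Conversely, a rational section $\varphi$ with even divisor defines the orientation $L=\cO(\divi(\varphi)/2)$, $\rho(a\otimes b)=ab\varphi$. These constructions are mutually inverse up to isomorphism.

\begin{defi}
A \emph{half-form} on a smooth variety $V$ over $S$ is a nonzero rational section of $\omega_V\otimes N$, taken up to multiplication by squares in $k(V)^\times$. Two oriented varieties over $(S,N)$ are \emph{birationally equivalent} if there is a birational map over $S$ between them which identifies their half-forms.
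\end{defi}

\begin{exam}\label{quadric_exam}
The form $dz_1\wedge\dots\wedge dz_n$ on $\bbA^n$ has double poles along the boundary of $(\bbP^1)^n$. We always give $(\bbP^1)^n$ the resulting orientation. The same form has a pole of order $n+1$ on $\bbP^n$, a pole of order $n$ on a split quadric of dimension $n\geq3$, and, for $n=3$, double poles on the variety of flags in $k^3$. Hence projective spaces of odd dimension, split quadrics of even dimension and this flag variety are birationally equivalent to products of projective lines. The complex quadric of dimension $4$ has signature $2$, while $(\bbP^1)^4$ has signature $0$.
\end{exam}

Now let $f:V\to S$ be proper, with $V$ smooth of dimension $n$, and let $\varphi$ be any nonzero rational section of $\omega_V\otimes N$. Put
$$\Theta_V=\cO_V(\lfloor\divi(\varphi)/2\rfloor)\subset k(V),\qquad \Delta_V=\divi(\varphi)-2\lfloor\divi(\varphi)/2\rfloor.$$
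The reduced divisor $\Delta_V$ is the \emph{odd divisor} of $\varphi$. The formula $a\otimes b\mapsto ab\varphi$ defines a morphism
$$\mu_V:\Theta_V\otimes\Theta_V\to\omega_V\otimes N$$
which vanishes exactly along $\Delta_V$. Replacing $(L,\rho)$ by $(\Theta_V,\mu_V)$ in \eqref{push_eq}, we obtain a possibly degenerate pairing
$$\beta_V:\RR f_*\Theta_V\LTens\RR f_*\Theta_V\to K.$$

\section{Birational invariance}\label{Inv_sec}

We keep $V$ and $\varphi$ as above. Let $\pi:V'\to V$ be a proper birational morphism with $V'$ smooth, and let $K_\pi$ be its relative canonical divisor. The divisor of $\varphi$ on $V'$ is $\pi^*\divi(\varphi)+K_\pi$. Therefore
\begin{equation}\label{theta_eq}
\Theta_{V'}=\pi^*\Theta_V\otimes\cO_{V'}\bigl(\lfloor(\pi^*\Delta_V+K_\pi)/2\rfloor\bigr).
\end{equation}
In particular $\pi^*\Theta_V\subset\Theta_{V'}$, and adjunction gives a morphism
$$u_\pi:\Theta_V\to\RR\pi_*\Theta_{V'}.$$
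For a second such morphism $\pi':V''\to V'$, we have
\begin{equation}\label{trans_eq}
u_{\pi\pi'}=\RR\pi_*(u_{\pi'})\circ u_\pi.
\end{equation}

\begin{lemm}\label{blow_lemm}
If $\Delta_V$ has normal crossings and $\pi$ is the blow-up of a smooth centre, then $u_\pi$ is an isomorphism.
\end{lemm}
\begin{proof}
We may assume that the centre $Z$ is connected, of codimension $c\geq2$. Let $E$ be the exceptional divisor and $m$ the multiplicity of $\Delta_V$ at the generic point of $Z$. The local branches of $\Delta_V$ containing $Z$ meet transversally, so $m\leq c$. Since $K_\pi=(c-1)E$ and the strict transform of $\Delta_V$ is reduced, formula \eqref{theta_eq} reads
$$\Theta_{V'}=\pi^*\Theta_V\otimes\cO(aE),\qquad 0\leq a=\Bigl\lfloor\frac{m+c-1}{2}\Bigr\rfloor\leq c-1.$$
For $1\leq l\leq c-1$, the sheaf $\cO(lE)/\cO((l-1)E)$ is $\cO(-l)$ on the $\bbP^{c-1}$-bundle $E\to Z$, and its derived direct image is zero. Hence $\cO_V\to\RR\pi_*\cO(aE)$ is an isomorphism. The projection formula concludes.
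\end{proof}

\begin{prop}\label{bir_prop}
If $\Delta_V$ and $\Delta_{V'}$ have simple normal crossings, then $u_\pi$ is an isomorphism for every proper birational morphism $\pi:V'\to V$.
\end{prop}
\begin{proof}
The statement is local on $V$ and does not involve $f$, so we may assume $N$ trivial. By Nagata's theorem and resolution of singularities \cite[Theorem 10.45]{Kollar13}, we can embed $V$ in a smooth complete variety on which the odd divisor of $\varphi$ still has simple normal crossings. We can do the same for $V'$ in such a way that $\pi$ extends. As $\pi$ is proper, $V'$ is the full preimage of $V$. We may thus assume that $V$ and $V'$ are complete.

Choose a dense open subset $U$ of $V\setminus\Delta_V$ over which $\pi$ is an isomorphism, and view it also inside $V'$. By principalization \cite[Theorem 3.35]{Kollar07}, there is a sequence of blow-ups $V_1\to\dots\to V$ with smooth centres outside $U$ such that $V_1\setminus U$ is a simple normal crossings divisor. It can be chosen so that, at each stage, the strict transform of $\Delta_V$ and the exceptional divisors together have simple normal crossings. Their union contains the odd divisor of $\varphi$. Choose $V_2\to\dots\to V'$ in the same way.

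We apply the weak factorization theorem \cite[Theorem 0.3.1]{AKMW} to $V_1\dashrightarrow V_2$. It gives smooth complete varieties $V_1=Y_0,Y_1,\dots,Y_r=V_2$ containing $U$ such that:
\begin{itemize}
\item[-] of two consecutive ones, one is the blow-up of the other along a smooth centre outside $U$;
\item[-] each $Y_i\setminus U$ is a normal crossings divisor;
\item[-] the identity of $U$ extends to a morphism from $Y_i$ to $V_1$ or to $V_2$.
\end{itemize}
The odd divisor on $Y_i$ lies in $Y_i\setminus U$, so it has normal crossings.

We have joined $V$ to $V'$ by a chain of blow-ups and blow-downs, all satisfying the hypothesis of Lemma \ref{blow_lemm}. Every member $Y$ of the chain has a birational morphism $g_Y$ to $V$. By the lemma and \eqref{trans_eq}, the property that $u_{g_Y}$ is an isomorphism passes from any member to its neighbours. It holds for $V$, hence for $V'$.
\end{proof}

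\begin{lemm}\label{pair_lemm}
For every $\pi$, the morphism $\RR f_*(u_\pi)$ pulls $\beta_{V'}$ back to $\beta_V$.
\end{lemm}
\begin{proof}
Consider the composition
$$\Theta_V\otimes\Theta_V\xrightarrow{u_\pi\otimes u_\pi}\RR\pi_*\Theta_{V'}\LTens\RR\pi_*\Theta_{V'}\xrightarrow{\ \mu_{V'}\ }\RR\pi_*(\omega_{V'}\otimes N)\xrightarrow{\ {\rm tr}_\pi\ }\omega_V\otimes N.$$
Its source and target are line bundles in degree zero, so it is a morphism of sheaves and is determined by its restriction to a dense open subset. It agrees with $\mu_V$ where $\pi$ is an isomorphism, and therefore everywhere. Now apply $\RR f_*$. The product maps $\RR f_*A\LTens\RR f_*B\to\RR f_*(A\LTens B)$ are natural and compatible with composition, and ${\rm tr}_{f\pi}={\rm tr}_f\circ\RR f_*({\rm tr}_\pi)$. This gives the claim.
\end{proof}

\begin{theo}[Birational invariance]\label{Inv_theo}
Let $(X,f,L,\rho)$ and $(X',f',L',\rho')$ be birationally equivalent oriented varieties over $(S,N)$. There is an isomorphism $\RR f_*L\simeq\RR f'_*L'$ in the derived category of $S$ which respects the forms \eqref{push_eq}. In particular
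$$\chi(X/S)=\chi(X'/S)\quad\text{in }\W^0(S,K),$$
and the same equality holds in the Grothendieck-Witt group.
\end{theo}
\begin{proof}
Identify the function fields, and represent the common half-form by $\varphi$. Then $\Delta_X$ and $\Delta_{X'}$ are empty, and the two orientations are $(\Theta_X,\mu_X)$ and $(\Theta_{X'},\mu_{X'})$. The closure of the graph in $X\times_SX'$ is proper over $X$ and over $X'$. Choose a resolution $V$ of it on which $\Delta_V$ has simple normal crossings, and let $g:V\to S$ be the structure map. By Proposition \ref{bir_prop} and Lemma \ref{pair_lemm}, both $\RR f_*L$ and $\RR f'_*L'$ are isometric to $(\RR g_*\Theta_V,\beta_V)$.
\end{proof}

\begin{rema}
The half-forms have to match: two theta characteristics on the same curve can have different cohomology. The theorem is also special to forms of rank one. The class of a rational point of $(\bbP^1)^4$ in $\W^4\simeq\W^0$ vanishes at the generic point, yet its push-forward generates $\W(k)$.
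\end{rema}

\begin{rema}
The same proof shows that the pair $(\RR f_*\Theta_V,\beta_V)$ is the same for all smooth models proper over $S$ on which $\Delta_V$ has simple normal crossings. A half-form can therefore come from an oriented variety only if this pairing is nondegenerate, and this may be tested on any such model.
\end{rema}

\section{Consequences in special cases}\label{Cons_sec}

\subsection{Birational morphisms}

If $S$ is a variety of dimension $n$, Theorem \ref{Inv_theo} says that all oriented resolutions of $S$ with a given half-form define the same fundamental class in the coherent Witt group $\W^0(S,K)$. For smooth $S$, this class can be computed.

\begin{coro}
Let $f:X\to Y$ be a proper birational morphism of smooth varieties, and assume that $L^{\otimes2}\simeq\omega_X\otimes f^*\omega_Y^{-1}$. Then $\RR^if_*L=0$ for $i>0$, and $f_*L$ is a line bundle with a nondegenerate form. The pull-back $f^*$ is split injective on all shifted and twisted Witt groups of $Y$.
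\end{coro}
\begin{proof}
Take $S=Y$ and $N=\omega_Y^{-1}$, so that $K=\cO_Y$. Since $f$ is an isomorphism over the points of codimension one, the half-form of $X$ has even divisor on $Y$. It thus makes $Y$ an oriented variety over $(Y,N)$, birationally equivalent to $X$. The first assertion follows from Theorem \ref{Inv_theo}. By the projection formula \cite[Theorem 5.7]{CH}, we have $f_*((L,\rho)\cdot f^*y)=\chi(X/Y)\cdot y$, and a form of rank one is invertible.
\end{proof}

\subsection{Complex varieties}

For a smooth complex projective variety, the orientations up to isomorphism are the spin structures \cite{Atiyah}.

\begin{coro}\label{complex_coro}
Birationally equivalent oriented complex projective varieties have the same numbers $\dim H^i(X,L)$, the same $\Ahat$-genus, the same $\alpha$-invariant and the same higher $\Ahat$-genera. If they are simply connected of dimension at least $3$ and one of them carries a Riemannian metric of positive scalar curvature, so does the other.
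\end{coro}
\begin{proof}
The first assertion is Theorem \ref{Inv_theo}. The $\Ahat$-genus is $\sum(-1)^i\dim H^i(X,L)$. It determines $\alpha$ for $n$ even, $\alpha$ is zero for $n\equiv3\bmod4$, and $\alpha$ is the parity of $\sum\dim H^{2i}(X,L)$ for $n\equiv1\bmod4$ \cite{Atiyah}. By Stolz's theorem \cite{Stolz}, the vanishing of $\alpha$ decides the existence of the metric in the stated range.

For the higher genera, take a projective $V$ in the proof of Theorem \ref{Inv_theo}. By Proposition \ref{bir_prop} and Grothendieck-Riemann-Roch, the class ${\rm ch}(\Theta_V)\,{\rm td}(V)\cap[V]$ maps to $\Ahat(X)\cap[X]$ and to $\Ahat(X')\cap[X']$. The three varieties have the same fundamental group $\Gamma$, so these two classes have the same image in $H_*(B\Gamma,\bbQ)$.
\end{proof}

\subsection{Minimal models}

When one of the varieties is minimal, no condition on the birational map is needed.

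\begin{coro}
Let $X$ be an oriented projective variety, birational to a smooth projective variety $Y$ with $\omega_Y$ nef. Then $Y$ has an orientation for which it is birationally equivalent to $X$.
\end{coro}
\begin{proof}
Choose a smooth projective $V$ with birational morphisms $p:V\to X$ and $q:V\to Y$. The divisor $K_p-K_q$ is $p$-nef and $p_*(K_q-K_p)$ is effective. By the negativity lemma \cite[Lemma 3.39]{KM}, $K_q\geq K_p$. Hence every $p$-exceptional divisor is $q$-exceptional, so every prime divisor of $Y$ appears on $X$. The half-form of $X$ therefore has even divisor on $Y$.
\end{proof}

For example, a spin projective manifold birational to an irreducible hyperk\"ahler manifold of dimension $2m$ has $\Ahat$-genus $m+1$. By the theorem of Lichnerowicz, it has no metric of positive scalar curvature.

\section{Special linear cobordism}\label{Cob_sec}

From now on, oriented varieties are projective over $k$. Let $\M=\MSL[\eta^{-1}]$ be the special linear cobordism spectrum with the Hopf map inverted. We put
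$$\M^i(S)=\M^{2i,i}(S),\qquad \M_n(k)=\M^{-n}(\Spec k).$$
By \cite{Haution}, the Thom classes of an $\eta$-periodic ${\rm SL}$-oriented ring spectrum extend uniquely to a multiplicative system of Thom classes for vector bundles with a square root of the determinant. An oriented variety $X$ of dimension $n$ therefore has a class $[X]\in\M_n(k)$, the push-forward of $1$, and $[X\times Y]=[X][Y]$.

We write $\W^*(k)=\W(k)[\beta^{\pm1}]$ for the sum of the groups $\W^i(k)$ over $i\in\bbZ$, with $\beta\in\W^{-4}(k)$, and $\Omega_*$ for the oriented cobordism ring of manifolds modulo torsion. The next statement collects the known results that we use.

\begin{theo}\label{known_theo}
\begin{enumerate}
\item The ring $\M_*(k)$ is a polynomial ring over $\W(k)$ with one generator in each degree $4n$, $n\geq1$. The map $\M_*(\bbQ)\otimes_{\W(\bbQ)}\W(k)\to\M_*(k)$ is an isomorphism.
\item There is a $\W(k)$-linear morphism of ring cohomology theories $\chi:\M^*\to\W^*$ which sends $[X]$ to $\chi(X)$. For every smooth variety $S$, it induces an isomorphism
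$$\M^*(S)\otimes_{\M_*(k)}\W^*(k)\simeq\W^*(S).$$
\item There is a morphism of graded rings $r:\M_*(\bbR)\to\Omega_*$ such that $r[X]=\pm[X(\bbR)]$ whenever $X(\bbR)$ is connected.
\end{enumerate}
\end{theo}
\begin{proof}
The first assertion of (1) is due to Bachmann and Hopkins \cite[\S1.2]{BH}. The second concerns, in each degree, a map between free modules of the same finite rank, so it can be tested modulo the maximal ideals of $\W(k)$. Modulo the fundamental ideal, it is the rigidity contained in \cite[Theorem D]{Zolotarev}. The other maximal ideals have odd residue characteristic, and by \cite{Bachmann}, $\M_*(k)[1/2]$ is the ring of locally constant functions from the space of orderings of $k$ to $\Omega_*[1/2]$.

The morphism and the isomorphism in (2) are the main result of \cite{Ananyevskiy}. The morphism preserves Thom classes and hence push-forwards. Levine and Raksit \cite[\S8]{LR} identify the motivic push-forward in hermitian $K$-theory along $X\to\Spec k$ with that of \cite{CH}. (A change of sign conventions multiplies $\chi(X)$ by a unit depending only on the dimension, which affects nothing below.)

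For (3), real realization takes $\MSL$ to $\MSO$ and $\eta$ to $\pm2$ \cite{BH}. It gives a ring morphism $\M_*(\bbR)\to\Omega_*[1/2]$. Its image lies in $\Omega_*$ because $\pi_{2n,n}\MSL\to\M_n(\bbR)$ is surjective \cite[Theorem C]{Zolotarev}. Realization respects Pontryagin-Thom maps, so it remains to see that the Thom class given by $(L,\rho)$ realizes to the usual Thom class of an oriented real bundle. This is true after pull-back to the complement $L^\times$ of the zero section of $L$, where the orientation becomes a trivialization of the determinant. The map $L^\times(\bbR)\to X(\bbR)$ is a double cover up to homotopy, so this pull-back is injective once $2$ is inverted.
\end{proof}

We also need some facts about $\Omega_*$, for which we refer to \cite[Chapter IX]{Stong}. For a partition $I=(m_1,\dots,m_l)$, let $s_I$ be the characteristic class given by the monomial symmetric function of the Pontryagin roots, and put $b_I=b_{m_1}\cdots b_{m_l}$. The map
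$$h:\Omega_*\to\bbZ[b_1,b_2,\dots],\qquad h(z)=\sum_Is_I(z)\,b_I$$
is a ring morphism, and $s_m^2=s_{2m}+2s_{m,m}$. For an odd prime $p$, the ring $\Omega_*/p$ is polynomial on generators of degrees $4n$. By Milnor's criterion, classes $z_n\in\Omega_{4n}$ are such generators if the $p$-adic valuation of $s_n(z_n)$ is $1$ when $2n+1$ is a power of $p$, and $0$ otherwise.

\section{Hilbert squares}\label{Hilb_sec}

In this section the base field is $\bbQ$. Let $Z$ be a geometrically connected oriented variety of dimension $2n\geq2$, with half-form $\varphi_Z$. Let $X=Z^{[2]}$ be its Hilbert scheme of two points. It is the quotient of the blow-up of $Z\times Z$ along the diagonal by the involution exchanging the factors. It is smooth, projective and geometrically connected, of dimension $4n$.

\subsection{Orientation and real points}

Write $\bbQ(Z\times Z)=\bbQ(X)(\delta)$ with $\delta^2=d\in\bbQ(X)$. The form $\theta=p_1^*\varphi_Z\wedge p_2^*\varphi_Z$ is invariant under the involution, because $Z$ has even dimension. It is thus a rational form on $X$.

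\begin{lemm}\label{hilbOr_lemm}
The form $\varphi_X=d^{\,n-1}\theta$ has even divisor, so it orients $X$.
\end{lemm}
\begin{proof}
The double cover of $X$ by the blow-up is ramified exactly along the exceptional divisor $E$. Let $D\subset X$ be the image of $E$. Along any other prime divisor of $X$, both $\theta$ and $d$ have even order. The divisor of $\theta$ on $Z\times Z$ has no component containing the diagonal, so $\ord_E\theta=2n-1$. As $\ord_E\theta=2\ord_D\theta+1$, we get $\ord_D\theta=n-1$. Finally $\ord_Dd$ is odd, so $\ord_D\varphi_X=(n-1)(\ord_Dd+1)$ is even.
\end{proof}

\begin{lemm}\label{real_lemm}
If $Z(\bbR)$ is empty, then $X(\bbR)$ is connected. For one of its two orientations, each of its Pontryagin numbers is half the corresponding number of $Z(\bbC)$.
\end{lemm}
\begin{proof}
A subscheme of length two of $Z_\bbR$ is a pair of distinct conjugate points. The map $z\mapsto\{z,\bar z\}$ is therefore a smooth double cover $Z(\bbC)\to X(\bbR)$. Conjugation preserves the orientation of $Z(\bbC)$, since the complex dimension is even.
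\end{proof}

\subsection{The quartic surface}

Let $X_1$ be the Hilbert square of the surface $z_0^4+z_1^4+z_2^4+z_3^4=0$, oriented by a regular $2$-form.

\begin{lemm}\label{K3_lemm}
The class $\chi(X_1)$ is $\beta$ times a unit of $\W(\bbQ)$, and $s_1(X_1(\bbR))=\pm24$.
\end{lemm}
\begin{proof}
The proof of Lemma \ref{hilbOr_lemm} shows that $\varphi_{X_1}$ has neither zeros nor poles, so $L=\cO$. The space $H^2(X_1,\cO)$ is the invariant part of $H^2(Z\times Z,\cO)$, and has dimension one. Thus $\chi(X_1)$ is given by a form of rank one. A K3 surface has $p_1=-48$, and Lemma \ref{real_lemm} applies.
\end{proof}

\subsection{Hypersurfaces of bidegree $(1,1)$}

Let $n\geq2$, let $j$ be even with $2\leq j\leq2n-2$, and put $i=2n+1-j$. Then $i$ is odd and $3\leq i\leq2n-1$. Let $Q\subset\bbP^{i+1}$ be the quadric $z_0^2+\dots+z_{i+1}^2=0$, and choose a smooth divisor
$$Z\subset Q\times\bbP^j$$
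of bidegree $(1,1)$. It is geometrically connected of dimension $2n$ and has no real points. Its canonical bundle $\cO(1-i,-j)$ is the square of $L=\cO((1-i)/2,-j/2)$. We denote by $X_{n,j}$ its Hilbert square, oriented by Lemma \ref{hilbOr_lemm}.

\begin{prop}\label{rational_prop}
The oriented variety $X_{n,j}$ is birationally equivalent to $(\bbP^1)^{4n}$.
\end{prop}
\begin{proof}
The generic fibre of $Z\to Q$ is a projective space of dimension $j-1\geq1$. Choose affine coordinates $u_1,\dots,u_{j-1}$ on it, with hyperplane at infinity $H$. Choose a rational section of $L$ whose divisor on this fibre is $-(j/2)H$. Its square $\varphi_Z$ has divisor $-jH$ on the fibre, as does $du_1\wedge\dots\wedge du_{j-1}$. Hence
$$\varphi_Z=du_1\wedge\dots\wedge du_{j-1}\wedge\xi$$
for a rational $i$-form $\xi$ on $Q$.

Let $F$ be the field of invariants of the involution on $\bbQ(Q\times Q)$. A general line in $\bbP^{i+1}$ meets $Q$ in two points, so $F$ is the function field of a Grassmannian. Thus $F=\bbQ(t_1,\dots,t_{2i})$. We may choose $\delta$ in $\bbQ(Q\times Q)$, and then $d\in F$. Writing $u_a$ and $u'_a$ for the coordinates on the two factors, put
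$$v_a=u_a+u'_a,\qquad w_a=\delta(u_a-u'_a).$$
These functions are invariant and generate $\bbQ(Z\times Z)$ over $F(\delta)$. Therefore $\bbQ(X_{n,j})=F(v,w)$. The change of variables is linear over $F(\delta)$, so
$$\theta=g\,dv_1\wedge\dots\wedge dv_{j-1}\wedge dw_1\wedge\dots\wedge dw_{j-1}\wedge dt_1\wedge\dots\wedge dt_{2i}$$
with $g\in F(\delta)^\times$. Since $\theta$ is invariant, $g$ lies in $F$. Replace the coordinate $v_1$ by $d^{\,n-1}gv_1$. Then $\varphi_X$ is the exterior product of the differentials of $4n$ functions which generate the function field.
\end{proof}

\begin{prop}\label{numbers_prop}
We have $s_n(X_{n,j}(\bbR))=\pm\binom{2n+1}{j}$. If $n$ is a power of $2$, the number $s_{n/2}^2(X_{n,j}(\bbR))$ is divisible by $4$.
\end{prop}
\begin{proof}
Let $x$ and $y$ be the hyperplane classes of $Q$ and $\bbP^j$. The integral over $Z(\bbC)$ of a polynomial $P(x,y)$ is twice the coefficient of $x^iy^j$ in $(x+y)P$. The $m$-th power sum of the Chern roots of the tangent bundle of $Z$ is
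$$\sigma_m=(i+2-2^m)x^m+(j+1)y^m-(x+y)^m,$$
and the class $s_m$ of the underlying real bundle is $\sigma_{2m}$. As $i$ and $j$ are smaller than $2n$, we have $\sigma_{2n}=-(x+y)^{2n}$, with integral $-2\binom{2n+1}{j}$.

Let $n$ be a power of $2$. Since $i$ is odd and $j$ is even, $\sigma_n\equiv x^n+y^n+(x+y)^n\equiv0$ modulo $2$ as a polynomial. The integral of $\sigma_n^2$ is thus divisible by $8$. Lemma \ref{real_lemm} gives both claims.
\end{proof}

\begin{exam}
For $n=j=2$, one finds $p_1^2=4$ and $p_2=7$. These are the Pontryagin numbers of the quaternionic projective plane.
\end{exam}

\section{The universal property}\label{Univ_sec}

\subsection{Generators}

For $n\geq2$, let $g_n$ be the greatest common divisor of the numbers $\binom{2n+1}{j}$ with $j$ even and $2\leq j\leq2n-2$. By Proposition \ref{numbers_prop} and Theorem \ref{known_theo} (3), there are integers $c_{n,j}$ such that the element
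$$x_n=\sum_jc_{n,j}[X_{n,j}]\in\M_{4n}(\bbQ)$$
satisfies $s_n(r(x_n))=g_n$. Put $x_1=[X_1]$. We use the same notation after extension of the base field.

\begin{theo}\label{Gen_theo}
For every field $k$ of characteristic zero, $\M_*(k)$ is the polynomial ring $\W(k)[x_1,x_2,\dots]$.
\end{theo}
\begin{proof}
In each degree, the monomials in the $x_n$ are as numerous as the rank of the free module $\M_*(k)$. We must show that their determinant is a unit. By Theorem \ref{known_theo} (1), it is enough to do so over $\bbQ$. The kernel of $\W(\bbQ)\to\W(\bbR)=\bbZ$ consists of nilpotent elements, so it is even enough to do so over $\bbR$. Write $R=\M_*(\bbR)=\bbZ[y_1,y_2,\dots]$. It suffices to prove that the $x_n$ generate $R/p$ for every prime $p$.

Let $p$ be odd. By Lemma \ref{K3_lemm} for $n=1$ and Lemma \ref{binom_lemm} for $n\geq2$, the classes $r(x_n)$ satisfy Milnor's criterion. They are therefore algebraically independent in $\Omega_*/p$, and so the $x_n$ are algebraically independent in $R/p$. By counting dimensions in each degree, they generate $R/p$.

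Now let $p=2$. Since $\chi(x_1)$ generates $\W^{-4}(\bbR)=\bbZ$, we have $x_1=\pm y_1$. Moreover $hr(x_1)=\pm24b_1$ is even. Thus $hr$ induces a ring morphism
$$\bar h:R/(2,x_1)=\bbF_2[y_2,y_3,\dots]\to\bbF_2[b_1,b_2,\dots].$$
By counting dimensions again, it is enough to show that the elements $\bar h(x_n)$, $n\geq2$, are algebraically independent.

If $n$ is not a power of $2$, then $g_n$ is odd by Lemma \ref{binom_lemm}, so $b_n$ occurs in $\bar h(x_n)$. If $n$ is a power of $2$, then $g_n\equiv2\bmod4$ and $b_n$ does not occur. In that case, Proposition \ref{numbers_prop} gives
$$2s_{n/2,n/2}(r(x_n))=s_{n/2}^2(r(x_n))-g_n\equiv2\mod4,$$
so $b_{n/2}^2$ occurs in $\bar h(x_n)$.

Order the monomials $b_{m_1}\cdots b_{m_l}$ first by $l$, then by $m_1^2+\dots+m_l^2$, and then lexicographically. This total order is compatible with multiplication. The smallest monomial of $\bar h(x_n)$ is $b_n$ if $n$ is not a power of $2$, and $b_{n/2}^2$ otherwise. These are powers of pairwise distinct variables. Distinct monomials in the $\bar h(x_n)$ therefore have distinct smallest terms, and are linearly independent.
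\end{proof}

\subsection{Cobordism modulo birational equivalence}

Recall that $\B_*(k)$ is the $\W(k)$-submodule of $\M_*(k)$ spanned by the differences $[X]-[X']$ of birationally equivalent oriented varieties.

\begin{theo}\label{Univ_theo}
For every field $k$ of characteristic zero,
$$\B_*(k)=(x_2,x_3,\dots)=\ker\bigl(\chi:\M_*(k)\to\W^*(k)\bigr),$$
and $\chi$ induces an isomorphism of rings $\M_*(k)/\B_*(k)\simeq\W(k)[\beta]$.
\end{theo}
\begin{proof}
By Theorem \ref{Gen_theo}, the ideal $(x_2,x_3,\dots)$ lies in the $\W(k)$-span of the classes $[X_{n,j}\times Y]$, where $Y$ is a product of varieties of Section \ref{Hilb_sec}. By Proposition \ref{rational_prop}, $X_{n,j}\times Y$ is birationally equivalent to $(\bbP^1)^{4n}\times Y$. The latter has class zero, because $[\bbP^1]\in\M_1(k)=0$. Hence $(x_2,x_3,\dots)\subset\B_*(k)$. Theorem \ref{Inv_theo} and Theorem \ref{known_theo} (2) give $\B_*(k)\subset\ker\chi$.

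The quotient of $\M_*(k)$ by $(x_2,x_3,\dots)$ is $\W(k)[x_1]$. By Lemma \ref{K3_lemm}, $\chi$ maps it isomorphically onto $\W(k)[\beta]$. Both inclusions are therefore equalities.
\end{proof}

\begin{coro}\label{Univ_coro}
\begin{enumerate}
\item A $\W(k)$-linear map from $\M_n(k)$ to a $\W(k)$-module takes equal values on birationally equivalent oriented varieties if and only if it factors through $\chi:\M_n(k)\to\W^{-n}(k)$.
\item For every smooth variety $S$, there is a natural isomorphism of rings
$$\bigl(\M^*(S)/\B_*(k)\M^*(S)\bigr)[x_1^{-1}]\simeq\W^*(S).$$
\item Let $\M^*\to A^*$ be a morphism of ring cohomology theories on smooth varieties. It factors through $\chi:\M^*\to\W^*$ if and only if it identifies the classes of birationally equivalent oriented varieties and makes $[X_1]$ invertible. The factorization is then unique.
\end{enumerate}
\end{coro}
\begin{proof}
Point (1) restates the theorem. The theorem also identifies $\W^*(k)$ with $(\M_*(k)/\B_*(k))[x_1^{-1}]$, so (2) follows from Theorem \ref{known_theo} (2). Point (3) follows from (2) by the universal properties of quotients and localizations.
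\end{proof}

\subsection{Chern numbers}

The corresponding question for rational Chern numbers has an elementary answer, given Corollary \ref{complex_coro}.

\begin{prop}
A rational linear combination of Chern numbers takes equal values on birationally equivalent oriented complex varieties if and only if it is a linear combination of the Todd genus and the $\Ahat$-genus.
\end{prop}
\begin{proof}
Both genera are invariant. For the converse, let $t=[\bbP^1]$ and let $y$ be the class of a K3 surface in the rational complex cobordism ring. For $n\geq3$, let $z_n$ be the class of $\bbP^n$ if $n$ is odd, and of the quadric of dimension $n$ if $n$ is even. The top power sums of their Chern roots are $2$, $-48$, $n+1$ and $2(n+2-2^n)$. None is zero, so these classes generate the ring. All of them are represented by oriented varieties, so the differences of birationally equivalent oriented varieties span an ideal $J$.

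By Example \ref{quadric_exam}, $J$ contains the $z_n-t^n$, and also $z'-t^3$, where $z'$ is the class of the flag variety. The Chern numbers $(c_1^3,c_1c_2,c_3)$ of $t^3$, $z_3$, $z'$ and $ty$ are
$$(48,24,8),\qquad(64,24,4),\qquad(48,24,6),\qquad(0,48,48).$$
With $w=y-2t^2$, this gives $tw=-6(z_3-t^3)-4(z'-t^3)\in J$. The quotient by $J$ is thus spanned in degree $n>0$ by $t^n$ and, if $n$ is even, $w^{n/2}$. The Todd genus takes the values $1$ and $0$ on $t$ and $w$, and the $\Ahat$-genus takes the values $0$ and $2$. They therefore span the dual of the quotient.
\end{proof}

\appendix

\section{Binomial coefficients}

The following computation is familiar from special unitary cobordism. We include its proof.

\begin{lemm}\label{binom_lemm}
Let $n\geq2$. For an odd prime $p$, the $p$-adic valuation of $g_n$ is $1$ if $2n+1$ is a power of $p$, and $0$ otherwise. The $2$-adic valuation of $g_n$ is $1$ if $n$ is a power of $2$, and $0$ otherwise.
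\end{lemm}
\begin{proof}
Put $m=2n+1\geq5$. Since $m$ is odd, the symmetry $j\mapsto m-j$ shows that $g_n$ is the greatest common divisor of all the $\binom mj$ with $2\leq j\leq m-2$. Let $p$ be a prime and let $p^a$ be its largest power not exceeding $m$. If $a=0$, none of these coefficients is divisible by $p$. If $a\geq1$ and $p^a\leq m-2$, then $\binom{m}{p^a}$ is prime to $p$ by Lucas's theorem.

There remain the cases $m=p^a$ with $p$ odd, and $m=2^a+1$ with $p=2$. In both, Lucas's theorem shows that $p$ divides all the coefficients. If $a\geq2$, then $\binom{m}{p^{a-1}}$ has valuation exactly $1$ by Kummer's theorem. If $a=1$, then $m=p\geq5$ and $\binom p2$ has valuation $1$.
\end{proof}

\end{document}
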